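\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,xspace}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\newtheorem*{mainagain}{Theorem~\ref{thm:main}}
\newenvironment{claimproof}{\noindent\textit{Proof of Claim \theclaim:}}{\hfill$\lrcorner$\par\medskip}

\newcommand{\kcol}{$k$-\textsc{Coloring}\xspace}
\newcommand{\DS}{\textsc{Dominating Set}\xspace}
\newcommand{\FPT}{\textsf{FPT}\xspace}
\newcommand{\XP}{\textsf{XP}\xspace}
\newcommand{\Wtwo}{\textsf{W[2]}\xspace}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ck}[2]{{#1}{:}{#2}}
\newcommand{\cur}{\,|\,}
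\newcommand{\ireset}{\mathsf{reset}}
\newcommand{\icopy}{\mathsf{copy}}
\newcommand{\ishare}{\mathsf{share}}
\renewcommand{\phi}{\varphi}

\title{Parameterized complexity of $k$-\textsc{Coloring}\\ in graphs with no even holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider \kcol in even-hole-free graphs, that is, graphs with no induced cycle of even length.
Chudnovsky, Gartland, Hajebi, Lokshtanov, and Spirkl proved that for every fixed $k$ the problem can be solved in polynomial time, where the degree of the polynomial depends on $k$.
We show that this dependence is unavoidable: \kcol in even-hole-free graphs is \Wtwo-hard when parameterized by $k$.

In particular, unless \FPT{} = \Wtwo, the chromatic number of an even-hole-free graph cannot be computed in polynomial time.
Under this assumption, this gives a negative answer to a question from the survey of Vu\v{s}kovi\'c [Appl.\ Anal.\ Discrete Math., 2010].
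\end{abstract}

\tableofcontents

\section{Introduction}
A \emph{hole} is an induced cycle with at least four vertices, and a graph is \emph{even-hole-free} if all its holes have odd length.
These graphs are often compared with perfect graphs, in which a largest clique, a largest independent set, and an optimal coloring can all be found in polynomial time~\cite{GLS}.
Much of the work on even-hole-free graphs asks whether the same is true for them; see the survey of Vu\v{s}kovi\'c~\cite{survey}.

Cliques are easy, as an even-hole-free graph has polynomially many maximal cliques.
For independent sets, Husi\'c, Thomass\'e, and Trotignon~\cite{HTT} gave a fixed-parameter (\FPT) algorithm.
Chudnovsky, Gartland, Hajebi, Lokshtanov, and Spirkl~\cite{treealpha} gave a quasipolynomial-time algorithm, and very recently Hoang~\cite{Hoang} obtained a polynomial-time one.

Less is known about coloring.
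Chudnovsky and Seymour~\cite{CS} proved that even-hole-free graphs satisfy $\chi \leq 2\omega-1$.
An optimal coloring can be found in polynomial time if we additionally forbid diamonds~\cite{KMV} or caps~\cite{CdSHV}.
For the whole class, the existence of such an algorithm is stated as an open problem in~\cite{survey,treealpha}.
The strongest general result comes from treewidth.
Sintiari and Trotignon~\cite{ST} constructed even-hole-free graphs with no $K_4$ and unbounded treewidth, called \emph{layered wheels}.
They conjectured that an $n$-vertex even-hole-free graph of bounded clique number has treewidth $\Oh(\log n)$.
This was proved by Chudnovsky et al.~\cite{logtw}, and it implies that \kcol can be solved in time $n^{f(k)}$ for some function $f$.
In other words, the problem is in \XP when parameterized by $k$.

It remained unknown whether $k$ can be taken out of the exponent.
There are precedents for both answers.
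In circular-arc graphs, \kcol is \FPT although computing the chromatic number is \textsf{NP}-hard~\cite{GJMP}.
In $2P_2$-free graphs, the problem is in \XP and was recently shown to be \textsf{W[1]}-hard by Rz\k{a}\.zewski~\cite{Rz}.

\paragraph{Our results.}
We settle the question for even-hole-free graphs.

\begin{theorem}\label{thm:main}
\kcol in even-hole-free graphs is \Wtwo-hard when parameterized by $k$.
\end{theorem}

Approximating the chromatic number within the factor $1+\frac{1}{k+1}$ is enough to decide $k$-colorability.
Thus we also obtain the following.

\begin{corollary}
Unless \FPT{} = \Wtwo, the chromatic number of $n$-vertex even-hole-free graphs cannot be computed in polynomial time.
Moreover, it cannot be $(1+\varepsilon)$-approximated in time $f(1/\varepsilon)\cdot n^{\Oh(1)}$ for any computable function $f$.
\end{corollary}

Our reduction takes time exponential in the parameter, so it does not prove \textsf{NP}-hardness.

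\paragraph{Our techniques.}
Since the treewidth is logarithmic, we keep information on about $\log n$ parallel tracks, each carrying many bits, while the number of colors stays independent of $n$.
The usual way of giving names to colors is to add a clique of palette vertices.
This tends to create even holes, so all our information is relative: it is the size of the intersection of two sets of colors.

The graph has three parts.
The first is a \emph{wire}, a long sequence of cliques in which consecutive cliques are joined by chain graphs, as in the rings of Boncompagni, Penev, and Vu\v{s}kovi\'c~\cite{BPV}.
The wire transports an ordered partition of the colors and, as in the reduction of Garey, Johnson, Miller, and Papadimitriou~\cite{GJMP}, allows some colors to be permuted at prescribed places.
The second part consists of \emph{hubs}, which are cliques attached to the wire at several places.
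Between two consecutive attachments, a hub stores a number: how many colors of its first half lie in a certain part of the partition.
The third part consists of local \emph{gadgets}, which pass these numbers on at each attachment.

The hubs form a variant of the layered wheels of~\cite{ST}.
Although unboundedly many hubs store numbers at the same place of the wire, six sets of colors suffice for all of them.
A short-lived hub borrows the colors of a long-lived one, records their arrangement in its own coloring, and is forced to restore this arrangement at its last attachment.
To exclude even holes, we wrap the wire around a circle of odd length.
A hole that is not local to one gadget is then either a single stretch of the wire closed by at most two hub vertices, or it goes around the circle once.

Section~\ref{sec:programs} defines an intermediate problem, Section~\ref{sec:schedules} describes the arrangement of hubs, and Section~\ref{sec:gadgets} constructs the gadgets.
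We put the parts together in Section~\ref{sec:main}.

\section{Preliminaries}
We use $[n]$ for the set $\{1,\ldots,n\}$.

\paragraph{Graph theory.}
Two disjoint vertex sets are \emph{complete} to each other if every vertex of one is adjacent to every vertex of the other, and \emph{anticomplete} if no edge joins them.
The length of a path is its number of edges.
For a coloring $\phi$ and a vertex set $X$, the set of colors appearing on $X$ is denoted by $\phi(X)$.
A hole never contains two vertices $u,v$ with $N[u]\subseteq N[v]$.
In particular, it does not contain two \emph{true twins}, i.e., vertices with $N[u]=N[v]$.

We need the standard description of circular-arc models of cycles.
All arcs are traversed in the same direction.

\begin{lemma}\label{lem:arcs}
Let $A_1,\ldots,A_c$, where $c\geq 4$, be closed arcs of a circle such that two of them intersect if and only if their indices are cyclically consecutive.
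Then, possibly after reversing the numbering, their starting points appear on the circle in this order.
Moreover, for every $i$, the arc $A_{i+1}$ starts inside $A_i$ and ends outside it, and $A_i$ starts outside $A_{i+1}$.
\end{lemma}

\paragraph{Parameterized complexity.}
Our terminology follows Cygan et al.~\cite{book}.
An instance of \DS is a pair $(H,r)$, and the question is whether the graph $H$ has vertices $v_1,\ldots,v_r$ such that every closed neighborhood contains one of them.
This problem is \Wtwo-hard when parameterized by $r$~\cite{book}.

\section{Register programs}\label{sec:programs}
Let $b\geq 1$ and $\ell\geq 2$.
We consider $\ell$ registers, each holding a value from $\{0,\ldots,b\}$.
A \emph{program} is a sequence of instructions.
Each instruction relates the vector $x$ of values before it to the vector $x'$ of values after it.
There are three kinds of instructions, where $\alpha,\beta,\delta\in\{0,\ldots,b\}$:
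\begin{itemize}
\item $\ireset(i,\alpha,\beta)$ requires that $x_i\leq\alpha$ and $x'_i\geq\beta$,
\item $\icopy(i,j,\delta)$, where $|i-j|=1$, requires that $x'_j\geq x_i+\delta$,
\item $\ishare(i)$ requires that $x'_i+x'_{i+1}\geq x_i+x_{i+1}-b$.
\end{itemize}
Every register $h$ whose new value is not mentioned must satisfy $x'_h\geq x_h$.
A \emph{run} is a sequence of vectors that satisfies all the requirements.
A run is \emph{exact} if it starts with $(b,\ldots,b)$, all inequalities involving $x'$ are equalities, and no $\ishare$ instruction increases a register.

\begin{lemma}\label{lem:program}
Given an instance $(H,r)$ of \DS with $n\geq 2$ vertices, in time $2^{\Oh(r)}\cdot n^{\Oh(1)}$ we can construct a program with $b=2^{r+3}$ and $\ell=\Oh(\log n+r)$ such that:
\begin{enumerate}
\item if $(H,r)$ is a yes-instance, then the program has an exact run, and
\item if the program has a run, then $(H,r)$ is a yes-instance.
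\end{enumerate}
\end{lemma}
\begin{proof}
Let $g=b/4$.
We build increasingly convenient operations out of the instructions.

\paragraph{Step 1: entries.}
We keep a list of \emph{entries} in consecutive registers.
The instruction $\icopy(i,j,0)$ moves an entry to a neighboring unused register, so we can open and close gaps in the list.
Moving never decreases an entry, and in an exact run it preserves the entry.
With a constant number of spare registers we can perform the following operations.
\begin{itemize}
\item \emph{Clone} an entry, i.e., replace it by two entries, each at least as large. This is a single $\icopy$.
\item \emph{Remove} an entry, requiring that it is at most $\alpha$. This is a single $\ireset$.
\item \emph{Insert a pair} of neighboring entries with sum at least $g$.
We reset two unused registers to $g$ and $b$ and apply $\ishare$.
An exact run can produce any pair with sum $g$.
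\item \emph{Add} two neighboring entries $x,y$, i.e., replace them by one entry that is at least $x+y$.
We raise both by $b/2$ using $\icopy$, apply $\ishare$, and remove the first entry with $\alpha=0$.
An exact run produces $x+y$, provided that $x,y\leq 2g$.
\end{itemize}

\paragraph{Step 2: variables.}
A \emph{variable} is a pair of neighboring entries, called its left and right \emph{rail}.
We \emph{create} a variable by inserting a pair.
We \emph{duplicate} it by inserting a pair between its rails and reading the four entries as two variables.
We \emph{destroy} it by adding its rails and removing the result with $\alpha=g$.
All variables will be destroyed by the end of the program.
The next claim uses the familiar fact that a closed chain of inequalities must be tight; see, e.g., \cite{Marx} and the selector gadget in~\cite{Rz}.

\begin{claim}
Fix a run and a created variable.
There is $v\in\{0,\ldots,g\}$ such that, in this variable and in all variables obtained from it by duplications, the left rail always equals $v$ and the right rail always equals $g-v$.
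\end{claim}
\begin{claimproof}
If these variables arise from $c$ insertions, then they have $2c$ rails and disappear in $c$ destructions.
The initial values of the rails sum to at least $cg$, their final values sum to at most $cg$, and no rail decreases.
So all rails are constant, and every inserted or destroyed pair has sum exactly $g$.
Now go through the duplications backwards in time.
If $(x,\bar x)$ was duplicated into $(x,\bar y)$ and $(y,\bar x)$, both with sum $g$, then $\bar y+y=g$ gives $x=y$ and $x+\bar x=g$.
\end{claimproof}

We call $v$ the \emph{value} of the variable.
We can now \emph{assert} an inequality $\pm v_1\pm v_2\pm v_3\leq\gamma$ on at most three consecutive variables, destroying them in the process.
For each of them, we clone the left rail if its sign is positive and the right rail otherwise.
We then destroy the variable and keep only the outer clone.
Finally, we add the clones and remove the result with $\alpha=\gamma+g\nu$, where $\nu$ is the number of negative signs.
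In all our uses $0\leq\alpha\leq b$.
Every run satisfies the asserted inequality, and an exact run can be continued whenever the inequality holds.

\paragraph{Step 3: transposing variables.}
We transpose two consecutive variables $x,y$ by a crossover in the style of planar reductions~\cite{Lich}.
In each line below, we first create and duplicate variables to get the list on the left, and then assert the inequality on the underlined variables:
\[
\begin{array}{lll}
(x,\underline{x,y,s},s,y)\to(x,s,y) &\quad\text{asserting} & x+y\leq s,\\
(y',\underline{y',x,s},s,y)\to(y',s,y) &\quad\text{asserting} & s\leq x+y',\\
(y',s,\underline{s,y,x'},x')\to(y',s,x') &\quad\text{asserting} & s\leq x'+y,\\
(y',\underline{y',s,x'},x')\to(y',x') &\quad\text{asserting} & x'+y'\leq s.
\end{array}
\]
These inequalities force $x'=x$ and $y'=y$, and they can be satisfied if $x,y\leq g/2=2^r$.
Hence, as long as the intended values are at most $2^r$, we can impose inequalities and equations of the above form on any three variables without losing them: we duplicate the variables and bring the duplicates together.

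\paragraph{Step 4: encoding the instance.}
Name the vertices of $H$ by distinct bit strings of length $\lambda=\lceil\log_2 n\rceil$.
Create variables $d_1,\ldots,d_\lambda$.
For $i\in[r]$, the $i$-th lowest bits of their values form a string $\sigma_i$.
A bit can be extracted with a constant number of temporary variables, by repeatedly imposing $e=d'+d'$, $d=e+z$, and $z\leq 1$.
A clause over such bits is enforced with a flag $t$, which is initially $0$.
For each literal $z$ or $1-z$ we replace $t$ by a new flag $t'$ with $t'\leq t+z$ or $t'\leq t+1-z$, respectively.
At the end we require $t\geq 1$.

For every $v\in V(H)$ we create variables $s_1,\ldots,s_r\leq 1$ and enforce the clause $s_1\vee\dots\vee s_r$.
For every $i\in[r]$ and every string $\sigma$ that is not the name of a vertex of $N[v]$, we enforce the clause ``$s_i=0$ or $\sigma_i\neq\sigma$''.
Then we destroy $s_1,\ldots,s_r$.

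In every run, the vertices named by $\sigma_1,\ldots,\sigma_r$ dominate $H$, and every solution gives an exact run.
At any moment there are $\lambda+r+\Oh(1)$ variables, which gives the bound on $\ell$.
\end{proof}

\section{Schedules}\label{sec:schedules}
This section describes the order in which the hubs will be attached to the wire.

\paragraph{Cells, checks, and exchanges.}
There are six \emph{cells}, arranged in a row.
The left end of the row is \emph{end $0$} and the right one is \emph{end $1$}.
Every \emph{hub} is assigned a cell, and many hubs may have the same cell.
A \emph{schedule} is a sequence of \emph{steps} of the following kinds.
\begin{itemize}
\item An \emph{exchange} transposes two neighboring cells of the row.
\item A \emph{single check} $\ck{s}{w}$ may appear when the cell of the hub $w$ is at end $s$.
\item A \emph{double check} $\ck{s}{wu}$ may appear when the cell of $w$ is at end $s$ and the cell of $u$ is next to it.
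We call $w$ the \emph{leader} and $u$ the \emph{follower}.
\end{itemize}
The number $s\in\{0,1\}$ is the \emph{side} of the check.
Two hubs are \emph{adjacent} if they appear together in a double check, so adjacent hubs have distinct cells.
The \emph{span} of a hub is the part of the schedule from its first to its last check.

A \emph{sweep} is the shortest sequence of exchanges that takes a given cell to a given end.
When describing a schedule, we leave the sweeps implicit.
Each single check $\ck{s}{w}$ is preceded by the sweep of the cell of $w$ to end $s$.
Each double check is preceded by the sweep for the follower and then the sweep for the leader.
Some of these sweeps are empty.

\paragraph{The construction.}
Fix $\ell\geq 2$ and an odd integer $N\geq 3$.
We define schedules $\cS_1,\ldots,\cS_\ell$.
The schedule $\cS_1$ has one hub $\rho$, whose cell is initially at end $0$, and $N$ checks $\ck0\rho,\ck1\rho,\ldots,\ck0\rho$.

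To obtain $\cS_{j+1}$, give an exchange of $\cS_j$ side $1$ if it involves end $1$, and side $0$ otherwise.
Insert \emph{idle} steps so that the sides of consecutive steps alternate.
A step with side $s$ does not involve the cell at end $1-s$, and we introduce a new hub with this cell for the step.
Consider a step with side $0$, let $z$ be its new hub, and let $z'$ be the new hub of the next step.
We replace the step by the \emph{piece}
\begin{equation}\label{eq:piece}
\ck0z,\quad \ck1z,\quad \text{\emph{body}},\quad \ck0{zz'},\quad \ck1z.
\end{equation}
The body of an idle step is empty, and the body of an exchange is the same exchange.
The body of $\ck0w$ is $\ck0{zw},\ \ck1z$.
The body of $\ck0{wu}$ consists of the eleven checks in Table~\ref{tab:body}.
Steps with side $1$ are treated symmetrically.
In the last piece we omit the last two checks of~\eqref{eq:piece}.
If the first step has side $s$ and new hub $z$, then we open $\cS_{j+1}$ with the check $\ck{(1-s)}{z}$.

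Each piece has the same effect on the row as the step it replaces, so $\cS_{j+1}$ is well defined.
Pieces have bounded length, so $\cS_\ell$ has $2^{\Oh(\ell)}N$ steps.
The part of $\cS_\ell$ that arises from the $h$-th check of $\cS_1$ is called \emph{round $h$}.

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c}
check & row of cells after the check & list after the check\\ \hline
(start) & $w\,u\cdots z$ & $u\,w\,z\cur$\\
$\ck0z$ & $z\,w\,u\cdots$ & $u\,w\cur z$\\
$\ck0w$ & $w\,z\,u\cdots$ & $u\cur w\,z$\\
$\ck1w$ & $z\,u\cdots w$ & $u\,w\cur z$\\
$\ck0{wu}$ & $w\,u\,z\cdots$ & $\cur w\,u\,z$\\
$\ck1w$ & $u\,z\cdots w$ & $w\cur u\,z$\\
$\ck1u$ & $z\cdots w\,u$ & $w\,u\cur z$\\
$\ck1z$ & $\cdots w\,u\,z$ & $w\,u\,z\cur$\\
$\ck0{zu}$ & $z\,u\cdots w$ & $w\cur z\,u$\\
$\ck1z$ & $u\cdots w\,z$ & $w\,z\cur u$\\
$\ck0{zw}$ & $z\,w\,u\cdots$ & $\cur z\,w\,u$\\
$\ck1z$ & $w\,u\cdots z$ & $z\cur w\,u$
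\end{tabular}
\caption{The body of $\ck0{wu}$. The dots stand for the other three cells. The last column is used in Lemma~\ref{lem:tracks}.}
\label{tab:body}
\end{table}

The check that follows a double check $\ck0{wu}$ is always $\ck1w$.
Right after it we may insert a \emph{loop}
\begin{equation}\label{eq:loop}
\ck1y,\quad \ck0{yy'},\quad \ck1y,\quad \ck1{y'},\quad \ck0{y'},\quad \ck0w,\quad \ck1w,
\end{equation}
where $y$ and $y'$ are new hubs with the cells of $w$ and $u$, respectively.
Loops for side $1$ are symmetric.
A loop leaves the row as it found it.
Hubs that are not introduced by loops are \emph{ordinary}.
Throughout this section, $\cS$ is a schedule obtained from $\cS_\ell$ by inserting loops for some of its double checks.

\paragraph{Parity.}
The first three properties below will exclude even holes.

\begin{lemma}\label{lem:parity}
The schedules $\cS_1,\ldots,\cS_\ell$ and $\cS$ have the following properties.
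\begin{enumerate}[(S1)]
\item\label{s:alt} Every hub appears in an odd number of checks, at least three, and their sides alternate.
\item\label{s:sep} If two hubs are nonadjacent, then one of them has no check in the span of the other.
\item\label{s:label} Let $u,v$ be adjacent hubs. List the checks containing at least one of them.
Label a check with its leader if it contains both,and otherwise with the one it contains.
Consecutive checks with different labels have the same side.
If the first and the last check have different labels, then they have different sides.
\item\label{s:flank} The previous and the next check of a double check $\ck{s}{wu}$ are both $\ck{(1-s)}{w}$.
Between the previous check and the sweep of $w$ to end $s$, no exchange involves end $1-s$.
Between the double check and the next check, there is only the sweep of $w$ back.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction; the case of $\cS_1$ is clear.
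Property~\ref{s:flank} can be read off from~\eqref{eq:piece} and Table~\ref{tab:body}.
In the body of a check with side $0$, the checks of each old hub alternate, and they begin and end with side $0$.
The checks of the new hub alternate, and they begin and end with side $1$.
This gives~\ref{s:alt}.
Two nonadjacent old hubs never appear in the same piece, and a new hub is adjacent to every other hub checked in its span.
This gives~\ref{s:sep}.
For~\ref{s:label}, there are three kinds of pairs.

\emph{Two old hubs.}
Each check in their list is replaced by a sequence that begins and ends with the same label and side as this check.
The label changes inside such a sequence only for the pair $w,u$ of Table~\ref{tab:body}.
There the sides and labels are $0w,1w,0w,1w,1u,0u,0w$, as required.

\emph{The new hub $z$ of a check with side $0$, and a hub $v$ of this check.}
Within the span of $z$, the condition can be read off from the body.
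The span begins and ends with label $z$ and side $1$.
By~\ref{s:alt}, the nearest checks of $v$ before and after the span, if they exist, also have side $1$.
The first and last labels of the list differ only if exactly one of these two checks exists.
Then the first or the last check of $v$ lies in the body, so both have side $0$, while those of $z$ have side $1$.

\emph{The hubs $z,z'$ of~\eqref{eq:piece}.}
All checks labeled $z$ come before all checks labeled $z'$.
The former begin and end with side $1$.
The latter begin with side $1$ and end with side $0$.

Finally, the hubs $y,y'$ of a loop behave like $z,z'$, and no other hub is checked in their spans.
Apart from that, a loop only replaces $\ck1w$ by $\ck1w,\ck0w,\ck1w$.
This preserves all four properties.
\end{proof}

\paragraph{Rigidity.}
Our graph will only \emph{allow} exchanges, so we must show that they are forced.
Suppose that every hub $v$ has a set $\phi(v)$ of $2b$ colors, and adjacent hubs have disjoint sets.
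An \emph{execution} of a schedule specifies, before and after every step, a row of six disjoint sets of $2b$ colors, called \emph{blocks}, subject to the following rules.
An exchange may redistribute the colors arbitrarily between its two blocks, and does not change the other blocks.
A check changes nothing and is \emph{true}: for each of its hubs $v$, the block at the position of the cell of $v$ is $\phi(v)$.
An exchange is \emph{faithful} if it transposes its two blocks.

\begin{lemma}\label{lem:rigid}
In every execution of $\cS$, all exchanges are faithful.
\end{lemma}
\begin{proof}
Consider a sweep after which the block at its end is $\phi(v)$.
All its exchanges are faithful in each of the following two situations.
\begin{enumerate}[(i)]
\item Before the sweep, the block at its starting position is $\phi(v)$.
Indeed, every color of $\phi(v)$ must then advance in every exchange.
\item The sweep is a single exchange, and before it the block at the end is $\phi(z)$ for a hub $z$ adjacent to $v$.
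Indeed, the other block must then be $\phi(v)$.
\end{enumerate}
Both tests also apply before a double check.
By~\ref{s:flank} and~(i), the sweep for the leader is faithful.
So, after the sweep for the follower $u$, the block at the end was $\phi(u)$.

We first prove the statement for $\cS_j$, by induction on $j$.
For $\cS_1$ it follows from~(i).
Take an execution of $\cS_{j+1}$ and go through the newly added sweeps in order.
The sweeps of $w$ before $\ck0w$ and of $u$ before $\ck0{wu}$ in Table~\ref{tab:body} satisfy~(ii).
Every other nonempty sweep concerns either a new hub that has already been checked, or an old hub that has already been checked in the current piece.
Since that check, the block of this hub took part only in faithful exchanges, because an exchange inherited from $\cS_j$ avoids the cell of its new hub.
So~(i) applies.

Thus all new exchanges are faithful, and in every piece their total effect is trivial.
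Each hub of an old check is checked in its body, and so the old check is true for the row at the beginning of the piece.
Consequently, the rows between the pieces form an execution of $\cS_j$.
By induction, the inherited exchanges are faithful too.

In the same way, all nonempty sweeps of a loop satisfy~(i) and have trivial total effect.
So an execution of $\cS$ yields an execution of $\cS_\ell$.
\end{proof}

\paragraph{Tracks.}
Each occurrence of an ordinary hub in a check of $\cS$ has an \emph{input} and an \emph{output}.
We link each output to the input of the next occurrence of the same hub.
In a single check, we link the input to the output.
In a double check, we link the input of each hub to the output of the \emph{other} hub.
The resulting paths are called \emph{tracks}.
A track begins at the first check of some hub and ends at the last check of some hub.

\begin{lemma}\label{lem:tracks}
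There are distinct tracks $R_1,\ldots,R_\ell$ such that, for every $i\in[\ell-1]$, every round contains a double check traversed by $R_i$ and $R_{i+1}$.
\end{lemma}
\begin{proof}
Loops only add single checks to the tracks, so it suffices to consider $\cS_\ell$.
Along each schedule $\cS_j$ we maintain a list of hubs with a cursor.
The check $\ck0w$ rewrites $w\cur$ as $\cur w$, the check $\ck0{wu}$ rewrites $u\,w\cur$ as $\cur w\,u$, and checks with side $1$ do the mirror images.
Hubs may be inserted before their first check and deleted after their last check.

For $\cS_1$ we start with the list $\rho\cur$.
The list for $\cS_{j+1}$ initially has one more hub than that for $\cS_j$, namely the one from the opening check.
At the beginning of a piece~\eqref{eq:piece}, it is the list for $\cS_j$ with $z$ placed just to the left of the cursor.
The same holds after the body; see Table~\ref{tab:body}.
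Then we perform a \emph{handover}.
We insert $z'$ to get $z'\,z\cur$, the last two checks of the piece give $z\cur z'$, and we delete $z$.
This is the starting position for the next piece, which has side $1$.
Old hubs are inserted and deleted between the pieces, at the same places as before, keeping the new hub next to the cursor.

It follows that at a moment between two steps of $\cS_j$, the list for $\cS_\ell$ is the list for $\cS_j$ with $\ell-j$ further hubs grouped around the cursor.
In particular, also in $\cS_\ell$, the handover above inserts $z'$ and deletes $z$ at the same distance from the left end of the list.

Now regard the list for $\cS_\ell$ as a row of \emph{slots}.
An insertion creates a slot, a deletion removes one, and a double check swaps the contents of two neighboring slots.
Thus every track stays in one slot, and every slot carries one track.
Any two handovers are disjoint or nested in time.
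By induction, starting from the innermost ones, every handover removes the slot that it created.
So the $\ell$ initial slots are never removed.
Let $R_1,\ldots,R_\ell$ be their tracks, from left to right.

In every round, $\rho$ moves from one extreme slot to the other.
It is never checked during a handover, so whenever it moves, only the initial slots are present.
The double checks containing $\rho$ are therefore as required.
\end{proof}

\section{Gadgets}\label{sec:gadgets}
From now on $k=12b$.
A gadget is a set $D$ of new vertices attached to four disjoint cliques $X,Q,L,R$.
The clique $X$ is complete to the other three, which are pairwise anticomplete.
The clique $Q$ is divided into \emph{parts} $Q^1,\ldots,Q^t$ of size $b$, where $t\in\{2,4\}$.
A vertex of $Q^i$ \emph{precedes} a vertex of $Q^j$ if $i<j$.
We have $|X|=k-tb$ and $|L|=|R|=tb/2$.
The graph induced by $X\cup Q\cup L\cup R\cup D$ is the \emph{local graph}.
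Since $K=X\cup Q$ is a clique of size $k$, in this section we identify the colors with the vertices of $K$.

\paragraph{Stack gadgets.}
A \emph{stack gadget} is made of cliques $D_1,\ldots,D_{c-1}$ and $P_1,\ldots,P_{c-2}$, some of which may be empty, where $c$ is even.
We set $D_0=L$ and $D_c=R$.
Each $D_i$ is complete to $D_{i+1}$ and to a set $U_i\subseteq K$, where $U_0=U_c=X$.
Each $P_i$ is complete to $D_i\cup D_{i+1}$ and to a set $V_i\subseteq K$.
There are no other edges.

We require that the sets $U_i,V_i$ come from the following process on two stacks $\Sigma_0,\Sigma_1$, whose indices are read modulo $2$.
At time $0$, the stack $\Sigma_0$ holds $X,Q^1,\ldots,Q^t$, from top to bottom.
At time $i\in[c-1]$, the set $U_i$ is taken from the top of $\Sigma_{i-1}$ and put on $\Sigma_i$, in any order.
After that, $V_i$ must be a top segment of $\Sigma_i$.
At time $c-1$, the stack $\Sigma_1$ must hold $X,Q^1,\ldots,Q^t$, from top to bottom.

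\begin{lemma}\label{lem:stack}
The local graph of a stack gadget is even-hole-free.
Furthermore, consider an induced path whose interior lies in $D$.
\begin{enumerate}
\item If it joins $L$ to $R$, then its length is even and its interior contains a neighbor of every vertex of $Q$.
\item If it joins $L\cup R$ to $q\in Q$, then its length is even and its interior contains a neighbor of every vertex that precedes $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the local graph, each $D_i$ and each $P_i$ consists of true twins, so we may treat it as one vertex.
After deleting $K$, the graph is chordal.
Each of its induced paths with at least two vertices has the form $f,D_{i+1},\ldots,D_{j-1},f'$, where $i<j$, $f\in\{D_i,P_i\}$, and $f'\in\{D_j,P_{j-1}\}$.
This path has length $j-i$.
The set $N(f)\cap K$ is a top segment of $\Sigma_i$ at time $i$, and $N(f')\cap K$ is a top segment of $\Sigma_{j-1}$ at time $j-1$.
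A vertex of $K$ with no neighbor in the interior of the path does not move between these two times.

A hole consists of such a path and one or two vertices of $K$.
If there is one, then it lies on both $\Sigma_i$ and $\Sigma_{j-1}$.
So $j-i$ is odd, and so is the length $j-i+2$ of the hole.
Otherwise, we have $q$ adjacent to $f$ but not to $f'$, and $q'$ adjacent to $f'$ but not to $f$.
If they were on the same stack, then each would lie above the other.
So $j-i$ is even, and the length $j-i+3$ is odd.

The only path as in the first item is $D_0,\ldots,D_c$, and every vertex of $Q$ moves at some time.
For the second item, by symmetry, let the path be $D_0,\ldots,D_{j-1},f',q$.
At time $j-1$ the vertex $q$ is still on $\Sigma_0$, so the length $j+1$ is even.
A vertex preceding $q$ has either moved by then, or it still lies above $q$ and is adjacent to $f'$.
\end{proof}

\paragraph{Passing numbers.}
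Let $S$ be a set divided into parts $S_1,S_2,S_3,S_4$ of sizes $a,a,a',a'$, and let $H\subseteq S$ have size $a+a'$.
We say that $H$ has \emph{profile} $(x,y)$ if it has $x,\ a-x,\ y,\ a'-y$ elements in the respective parts.
We say that $H$ \emph{dominates} $(x,y)$ if $|H\cap S_1|\geq x$ and $|H\cap S_4|\leq a'-y$.

\begin{lemma}\label{lem:gadgets}
There are the following stack gadgets with $\Oh(b)$ vertices.
Below, $\phi$ is a proper $k$-coloring of $K\cup L\cup R$, and we ask whether it extends to the gadget.
\begin{enumerate}
\item Let $t=2$, $x=|Q^1\setminus\phi(L)|$, and $x'=|Q^1\cap\phi(R)|$.
For the \emph{$(\alpha,\beta)$-reset gadget}, $\phi$ extends if and only if $x\leq\alpha$ and $x'\geq\beta$.
For the \emph{plain gadget}, $\phi$ extends only if $x'\geq x$, and it does extend if $x'=x$.
\item Let $t=4$ and let $f(x,y)$ be one of $(y,x)$, $(x+\delta,x)$, and $(y,y+\delta)$, where $0\leq\delta\leq b$.
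If $\phi$ extends to the \emph{$f$-gadget} and $Q\setminus\phi(L)$ dominates $(x,y)$, then $\phi(R)$ dominates $f(x,y)$.
If $Q\setminus\phi(L)$ has profile $(x,y)$ and $\phi(R)$ has profile $f(x,y)$, then $\phi$ extends.
For $f(x,y)=(y,x)$, we call this gadget \emph{plain}.
\end{enumerate}
\end{lemma}
\begin{proof}
For the reset gadget, take $c=6$, $U_3=K$, and $U_i=X\cup Q^1$ for $i\in\{1,2,4,5\}$.
Let $|D_1|=b-\alpha$ and $|D_5|=\beta$, and let all other cliques be empty.
There are $b-x$ colors available for $D_1$ and $x'$ colors available for $D_5$, as required.

\paragraph{A phase.}
Each of the other gadgets consists of three \emph{phases}.
A phase has a \emph{source} $S\subseteq K$ with parts of sizes $a,a,a',a'$, and a disjoint \emph{target} $T\subseteq K$ with parts of sizes $a',a',a,a$.
It contributes seven consecutive cliques $D_i$, which we denote by
\[
H_0,\ B_1,\ H_1,\ B_2,\ H_2,\ B_3,\ H_3.
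\]
It also contributes six of the cliques $P_i$: for $j\in[3]$, a clique $C_j$ attached to $H_{j-1}\cup B_j$ and a clique $C'_j$ attached to $B_j\cup H_j$.
All thirteen cliques are complete to $I=K\setminus(S\cup T)$.
In addition, $H_0$ is complete to $T$, $H_3$ is complete to $S$, $C_j$ is complete to $M_j$, and $C'_j$ is complete to $N_j$.
The sizes are
\[
|H_0|=a+a',\qquad |B_j|=|S\cup T|-w_j,\qquad |C_j|=w_j-|H_{j-1}|,\qquad |C'_j|=w_j-|H_j|.
\]
In a \emph{plain phase}, the remaining parameters are as follows.
\[
\begin{array}{c|c|c|c|c}
j & N_j & M_j & |H_j| & w_j\\ \hline
1 & S_1\cup S_2\cup S_3 & \emptyset & a+a' & a+2a'\\
2 & S_1 & T_1 & a+a' & 2a+2a'\\
3 & \emptyset & T_1\cup T_2\cup T_3 & a+a' & 2a+a'
\end{array}
\]
A \emph{copying phase} has $a=a'=b$ and differs in four entries: $N_1=S_1$, $|H_1|=b-\delta$, $w_1=4b-\delta$, and $w_2=2b$.

We use the symbol $H_j$ also for the set of colors of this clique.
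Each of the cliques $H_{j-1}\cup C_j\cup B_j$ and $B_j\cup C'_j\cup H_j$ uses exactly the colors of $S\cup T$.
So $H_{j-1}\cup C_j$ and $C'_j\cup H_j$ use the same set $W_j$ of $w_j$ colors.
Hence the sets $H_0\subseteq S$, $H_1$, $H_2$, and $H_3\subseteq T$ extend to a coloring of the phase if and only if for each $j$ there is $W_j\subseteq S\cup T$ of size $w_j$ with
\begin{equation}\label{eq:W}
H_{j-1}\cup H_j\subseteq W_j,\qquad W_j\cap M_j\subseteq H_{j-1},\qquad W_j\cap N_j\subseteq H_j.
\end{equation}
Let $g(x,y)=(y,x)$ for a plain phase, and $g(x,y)=(x+\delta,x)$ for a copying phase.

\begin{claim}
If the phase is properly colored and $H_0$ dominates $(x,y)$, then $T\setminus H_3$ dominates $g(x,y)$.
\end{claim}
\begin{claimproof}
By~\eqref{eq:W}, we have $H_{j-1}\cap N_j\subseteq H_j$ and $H_j\cap M_j\subseteq H_{j-1}$.
So each of $H_1,H_2$ has at least $x$ colors in $S_1$.
Therefore $H_2$, and then also $H_3$, has at most $a+a'-x$ colors in $M_3$.
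This gives $|T_4\setminus H_3|\leq a-x$.

Next, $H_3\cap T_1\subseteq H_1$.
In a plain phase, $H_1$ has at least $a+y$ colors in $N_1$, and thus at most $a'-y$ in $T_1$.
In a copying phase, it has at most $b-\delta-x$ colors in $T_1$.
So $|T_1\setminus H_3|$ is at least $y$ or at least $x+\delta$, respectively.
\end{claimproof}

\begin{claim}
If $H_0$ has profile $(x,y)$ and $T\setminus H_3$ has profile $g(x,y)$, then $H_0$ and $H_3$ extend to a coloring of the phase.
\end{claim}
\begin{claimproof}
Let $H_1=(H_0\cap N_1)\cup(H_3\cap T_1)$ and $H_2=(H_0\cap S_1)\cup(H_3\cap M_3)$.
Let $W_1=H_1\cup(S\setminus N_1)$ and $W_3=H_3\cup S_1$.
Finally, let $W_2=H_2\cup S_2\cup S_3$ in a plain phase, and $W_2=H_2$ in a copying phase.
These sets have the prescribed sizes and satisfy~\eqref{eq:W}.
\end{claimproof}

\paragraph{Combining three phases.}
Choose disjoint sets $Z,Z'\subseteq X$ of size $|Q|$; this is possible as $|X|\geq 8b$.
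We concatenate three phases, whose sources and targets are $(Q,Z)$, $(Z,Z')$, and $(Z',Q)$, so that $c=22$.
Each of $Z,Z'$ has the same parts in both of its phases.
If $t=4$, then the parts of $Q$ are $Q^1,\ldots,Q^4$ in both of its phases.
If $t=2$, then they are $Q^1,Q^2,\emptyset,\emptyset$ in the first phase and $\emptyset,\emptyset,Q^1,Q^2$ in the third.

Let us verify that this is a stack gadget.
Before each phase, all of $K$ is on one stack, with $S$ at the bottom and its parts in order.
For $H_0$ we move $T\cup I$, putting $I$ on top of $T_1,\ldots,T_4$.
For the next five cliques we move only $I$.
So the sets $I\cup M_j$ and $I\cup N_j$ are top segments of the right stacks at the right times.
For $H_3$ we move $S\cup I$, in the order needed next.
Now all of $K$ is again on one stack, with $T$ at the bottom.

In the first phase, $H_0$ must be $Q\setminus\phi(L)$.
In each later phase, $H_0$ must be the set $T\setminus H_3$ of the previous one.
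Similarly, $\phi(R)$ must be the set $T\setminus H_3$ of the last phase.
These are the only constraints between the phases, so the gadget realizes the composition of their three maps $g$.
Three plain phases give the plain gadgets.
Making the first phase copying gives $f(x,y)=(x+\delta,x)$, and making the second one copying gives $f(x,y)=(y,y+\delta)$.
\end{proof}

\section{\kcol in even-hole-free graphs}\label{sec:main}
We now turn a register program into a graph.

\begin{theorem}\label{thm:simulation}
Given a program with $\ell$ registers, maximum value $b$, and $N_0\geq 1$ instructions, in time $2^{\Oh(\ell)}\cdot(bN_0)^{\Oh(1)}$ we can construct an even-hole-free graph $G$ such that, for $k=12b$:
\begin{enumerate}
\item if the program has an exact run, then $G$ is $k$-colorable, and
\item if $G$ is $k$-colorable, then the program has a run.
\end{enumerate}
\end{theorem}
\begin{proof}
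Take the schedule $\cS_\ell$ with an odd number $N\in\{N_0+2,N_0+3\}$ of rounds, and the tracks $R_1,\ldots,R_\ell$ from Lemma~\ref{lem:tracks}.
By~\ref{s:flank}, every round also contains a single check on each $R_i$.

\paragraph{Choosing the gadgets.}
We represent the $h$-th instruction in round $h+1$.
\begin{itemize}
\item For $\ireset(i,\alpha,\beta)$, we assign the $(\alpha,\beta)$-reset gadget to a single check on $R_i$.
\item For $\icopy(i,j,\delta)$, we assign an $f$-gadget to a double check traversed by $R_i$ and $R_j$.
We take $f(x,y)=(x+\delta,x)$ if $R_i$ enters it through the leader, and $f(x,y)=(y,y+\delta)$ otherwise.
\item For $\ishare(i)$, we insert a loop for a double check traversed by $R_i$ and $R_{i+1}$.
The third check of the loop gets the $(0,b)$-reset gadget.
\end{itemize}
Call the resulting schedule $\cS$.
On \emph{every} track, we assign the $(0,b)$-reset gadget to the first single check, and the $(b,b)$-reset gadget to the last single check if it is a different one.
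For $R_1,\ldots,R_\ell$, these checks lie outside rounds $2,\ldots,N-1$.
All remaining checks get plain gadgets.

\paragraph{Hubs.}
Each hub $v$ becomes a clique $E_v\cup F_v$, where $|E_v|=|F_v|=b$.
The cliques of adjacent hubs are complete to each other.
We write $\phi(v)$ for $\phi(E_v\cup F_v)$.

\paragraph{Wire.}
The wire is a sequence of cliques $X_1,\ldots,X_m$, called \emph{columns}, where $m$ is odd.
An \emph{unmarked} column $X_p$ consists of twelve classes $X_{p,1},\ldots,X_{p,12}$ of size $b$.
A \emph{marked} column $X_p$ represents a check whose side is $p \bmod 2$.
Let $Q_p$ be the clique with parts $E_w,F_w$ if this check is $\ck{s}{w}$, and with parts $E_w,F_w,E_u,F_u$ if it is $\ck{s}{wu}$.
If $Q_p$ has $t$ parts, then $X_p$ has only the classes $X_{p,1},\ldots,X_{p,12-t}$, and it is complete to $Q_p$.

We make $X_{p,i}$ complete to $X_{p+1,j}$ whenever $i+j\leq 12$.
Between two consecutive unmarked columns we may place one \emph{mixing}: for some $i\in[11]$, we delete the edges between $X_{p,i}$ and $X_{p+1,12-i}$.
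At each marked column we attach the gadget of its check.
Here $X=X_p$, $Q=Q_p$, and $L$ and $R$ are the unions of the first $t/2$ classes of $X_{p-1}$ and $X_{p+1}$, respectively.

Before we place the mixings and the marked columns, let us see how they act on a proper $k$-coloring $\phi$.
The \emph{state} of an unmarked column $X_p$ is the row of twelve sets $\phi(X_{p,1}),\ldots,\phi(X_{p,12})$, written from left to right if $p$ is odd, and from right to left otherwise.
We call these sets \emph{halves}, and we group them into six blocks of two.
The first $i$ classes of a column and the first $12-i$ classes of the next column form a clique of size $k$, provided that they exist and there is no mixing at $i$.
This has the following consequences.
\begin{itemize}
\item Two consecutive unmarked columns without a mixing have the same state.
\item A mixing redistributes the colors between two neighboring halves and changes nothing else.
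\item Let $X_p$ be marked, with side $s$.
In the states of $X_{p-1}$ and $X_{p+1}$, the $t$ halves nearest to end $s$ have union $\phi(Q_p)$, and all other halves agree.
\end{itemize}
Conversely, any sequence of states obeying these rules gives a proper coloring of the columns.

We implement the steps of $\cS$ from left to right.
An exchange becomes four mixings of the four halves in its two blocks, at positions $(2,3)$, $(1,2)$, $(3,4)$, $(2,3)$.
A single check becomes a marked column.
A double check $\ck{s}{wu}$ is implemented together with the exchanges directly before and after it, which by~\ref{s:flank} transpose the cells of $w$ and $u$.
These three steps become a mixing, a marked column, and another mixing.
Both mixings act on the second and third half from end $s$.
We add unmarked columns so that the parities are correct, marked columns are at distance at least $3$, and $X_1,X_m$ are unmarked.
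This defines $G$, and the bound on the running time is immediate.

\paragraph{Even-hole-freeness.}
Let $C$ be a hole in $G$.
By Lemma~\ref{lem:stack}, we may assume that $C$ is not contained in a local graph.
A \emph{segment} is a component of the graph obtained from $C$ by deleting all hub vertices.

\begin{claim}\label{clm:segment}
The hole $C$ contains a hub vertex, and it has at most one vertex in each unmarked column.
For every segment there are marked columns $X_p,X_{p'}$ with $p<p'$ such that:
\begin{enumerate}[(a)]
\item the segment meets every unmarked column between them, and it is the interior of a walk along $C$ from some $q\in Q_p$ to some $q'\in Q_{p'}$ (possibly $q=q'$),
\item the length of this walk has the parity of $p'-p$, and
\item no vertex of $C$ precedes $q$ in $Q_p$, precedes $q'$ in $Q_{p'}$, or belongs to $Q_{p''}$ for $p<p''<p'$.
\end{enumerate}
\end{claim}
\begin{claimproof}
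The closed neighborhoods of the vertices of an unmarked column are nested, so $C$ contains at most one of these vertices.
The neighbors of such a vertex on either side of its column, including those in a gadget, form a clique.
So $C$ crosses the column from one side to the other.

Let $X_p$ be marked and let $D$ be its gadget.
Suppose that $C$ meets $D$, and consider a maximal subpath of $C$ in $D$.
Its two neighbors on $C$ are distinct and nonadjacent, as otherwise $C$ would lie in the local graph.
Hence they belong to two different sets among $L,R,Q_p$, and Lemma~\ref{lem:stack} applies.
Moreover, $C$ avoids $X_p$, which is complete to both of these neighbors.
Suppose now that $C$ avoids $D$.
Then it has at most one vertex in $X_p$, because the closed neighborhoods of these vertices are nested in $G-D$.
This vertex is complete to $Q_p$, and its neighbors on $C$ belong to two different sets among $X_{p-1},X_{p+1},Q_p$.

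It follows that $C$ cannot turn back without visiting a hub.
So each segment moves monotonically along the wire, from one marked column to another.
It passes each intermediate marked column by a path of even length, and the paths from $q$ to $X_{p+1}$ and from $X_{p'-1}$ to $q'$ have even length too.
This proves~(a) and~(b).
A vertex as in~(c) would give a chord of $C$.
\end{claimproof}

We use the circle $\mathbb{R}/m\mathbb{Z}$.
If a hub vertex $q$ is in the $i$-th part of $Q_p$, then we give it the interval $[p-\frac1{4i},p+\frac1{4i}]$.
Let $J(q)$ be the union of all intervals of $q$.
For a segment $e$ as in Claim~\ref{clm:segment}, let $J(e)$ be the closed interval from the right end of the interval of $q$ at $p$ to the left end of the interval of $q'$ at $p'$.
A \emph{gap} of one of these sets is a component of its complement.
We measure the length of an arc after rounding its endpoints to the nearest integers.
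As $m$ is odd, we have the following two properties.
\begin{enumerate}[(P1)]
\item\label{p:gap} Every gap of $J(q)$ has odd length. This follows from~\ref{s:alt}.
\item\label{p:switch} Let $q,q'$ be adjacent hub vertices.
An arc from a point of $J(q)\setminus J(q')$ to a point of $J(q')\setminus J(q)$, whose interior avoids both sets, has even length.
Indeed, $q$ and $q'$ must belong to different hubs, and the arc joins two cyclically consecutive checks with different labels in the sense of~\ref{s:label}.
\end{enumerate}

\begin{claim}
The hole $C$ has odd length.
\end{claim}
\begin{claimproof}
Regard $C$ as a cyclic sequence of \emph{elements}, namely hub vertices and segments.
By Claim~\ref{clm:segment}, and since $C$ has no true twins, the interval of a segment meets the sets of the other elements only in its two endpoints.
Each endpoint belongs only to the set of the corresponding neighbor of the segment.

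If there are two elements, then the interior of the interval of the segment is a gap of the hub vertex, and $C$ is odd by~\ref{p:gap}.
If there are three, then $C$ consists of an edge $qq'$ and a path that is even by~\ref{p:switch}.
So suppose that there are at least four elements.

The sets of consecutive elements intersect.
For two nonconsecutive elements, the set of each lies in one gap of the set of the other; for two hub vertices this is~\ref{s:sep}.
The elements that are not consecutive with a given element $e$ form a path.
So their sets all lie in the same gap of $J(e)$.
Let $A(e)$ be the closed arc complementary to this gap.
The arcs of consecutive elements intersect and all other pairs are disjoint, so Lemma~\ref{lem:arcs} applies.
By~\ref{p:gap}, the arc of every hub vertex has even length.

Let $q,q'$ be successive hub vertices of $C$, in the order given by Lemma~\ref{lem:arcs}.
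Let $d$ be the length of the arc from the start of $A(q)$ to the start of $A(q')$.
If $qq'$ is an edge of $C$, then the arc from the end of $A(q')$ to the start of $A(q)$ has even length by~\ref{p:switch}.
So $d\equiv m\equiv 1\pmod 2$.
Otherwise, a segment $e$ lies between $q$ and $q'$.
Then $A(q)$ ends where $J(e)$ starts, and $A(q')$ starts where $J(e)$ ends.
So $d$ has the parity of the length of $J(e)$.
In both cases, $d$ has the parity of the number of edges of $C$ from $q$ to $q'$.
The numbers $d$ sum to $m$, which is odd.
\end{claimproof}

\paragraph{Equivalence of instances.}
Given a coloring $\phi$, we assign numbers to the inputs and outputs, this time for all hubs.
Consider an occurrence of a hub $v$ in a check with side $s$.
In the block at the position of the cell of $v$, take the half nearer to end $s$.
Let $A$ be this half just before the implementation of the check, and let $A'$ be this half just after it.
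The value of the input is $|\phi(E_v)\setminus A|$, and the value of the output is $|\phi(E_v)\cap A'|$.

\begin{claim}
If $G$ has a proper $k$-coloring $\phi$, then the program has a run.
\end{claim}
\begin{claimproof}
\emph{Cells.}
Consider the implementation of a double check $\ck{s}{wu}$.
Before and after it, the two blocks nearest to end $s$ have union $\phi(u)\cup\phi(w)$.
By~\ref{s:flank}, the colors of $\phi(w)$ come from the opposite end and return there, and the implemented parts of these two sweeps avoid end $s$.
So, at both moments, the block at end $s$ is $\phi(u)$ and the next one is $\phi(w)$.
Treating the two omitted exchanges as faithful, we see that the blocks form an execution of $\cS$.
By Lemma~\ref{lem:rigid}, every exchange is faithful.
Thus each cell has a fixed set of colors, equal to $\phi(v)$ for each of its hubs $v$.

An implemented exchange also preserves the two halves of each block, and their order.
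Indeed, in its four mixings, a color from the first half cannot reach the fourth one, and vice versa.
So the halves of a cell can change only at the checks of its hubs.

\emph{Checks.}
At a single check, the input and the output are the numbers $x,x'$ of Lemma~\ref{lem:gadgets}.
Consider a double check, where the leader $w$ has input $x$ and the follower $u$ has input $y$.
Before it, the halves are $u_1,u_2,w_1,w_2$, counting from end $s$.
Whatever the mixing does, $\phi(L)$ contains $u_1$ and avoids $w_2$.
So $\phi(Q)\setminus\phi(L)$ dominates $(x,y)$, and hence $\phi(R)$ dominates $f(x,y)$.
If the halves after the check are $u'_1,u'_2,w'_1,w'_2$, then $\phi(R)$ contains $u'_1$ and avoids $w'_2$.
So the outputs of $w$ and $u$ are at least the first and the second coordinate of $f(x,y)$, respectively.

\emph{First and last checks.}
The first input of every ordinary hub is $0$.
Indeed, if its first check is single, then this check has the $(0,b)$-reset gadget.
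Otherwise, by~\ref{s:flank}, the hub is the follower in a plain double check.
Then its input is at most the output of the leader, which is the input of the very next check, and that check has the $(0,b)$-reset gadget.
Symmetrically, the last output of every ordinary hub is $b$.

In a loop~\eqref{eq:loop}, the reset gadget ensures that the last output of $y$ is $b$ and the first input of $y'$ is $0$.
Moreover, if the first input of $y$ is $\tau$, then the last output of $y'$ is at least $\tau$.

The first and the last check of any hub $z$ have the same side.
Let $A$ be the half of its cell nearer to this side before the first check, and let $A'$ be this half after the last check.
If the first input of $z$ is $\xi$ and the last output is $\eta$, then
\begin{equation}\label{eq:restore}
|A\setminus A'|\leq|A\setminus\phi(E_z)|+|\phi(E_z)\setminus A'|=\xi+(b-\eta).
\end{equation}
In particular, every ordinary hub leaves the halves of its cell as it found them.

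\emph{Between checks.}
Consider two consecutive checks of an ordinary hub $v$.
They have opposite sides, so the output of the first and the input of the second count the colors of $\phi(E_v)$ in the same half of the cell.
By~\ref{s:sep}, any other hub with this cell that is checked in between has its whole span in between, and such spans are nested or disjoint.
Apply~\eqref{eq:restore} to the maximal ones.
The input equals the previous output unless one of them is the span of a hub from a loop.
This happens only if $v$ is the hub $w$ or $u$ of that loop.
Then the value drops by at most $\tau$ for $w$, and by at most $b-\tau$ for $u$.

Altogether, the values along $R_1,\ldots,R_\ell$ satisfy the requirements of each instruction at the place where it is represented, and they do not decrease elsewhere.
The first inputs on these tracks after rounds $1,\ldots,N_0+1$ therefore form a run.
\end{claimproof}

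\begin{claim}
If the program has an exact run, then $G$ is $k$-colorable.
\end{claim}
\begin{claimproof}
We first prescribe all inputs and outputs.
Every track has value $0$ up to its first single check, value $b$ right after it, and value $b$ after its last single check.
In between, $R_i$ follows the $i$-th register of the exact run, and all other tracks have value $b$.
Consider a loop~\eqref{eq:loop}.
The run decreases the value held by $w$ by some $\tau\geq 0$, and the value held by $u$ by $b-\tau\geq 0$.
The value $\tau$ is passed from the first input of $y$ to the last output of $y'$.
The first input of $y'$ is $0$, and it is passed to the reset gadget of $y$, whose output is $b$.

Give each cell its own $2b$ colors, and color the graph from left to right.
Every mixing swaps its two halves.
At the first check of an ordinary hub $v$, we let $\phi(E_v)$ be the half $A$, and we give the other half to $F_v$.
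At each check of $v$, we let $A'$ be any $b$ colors of the cell that give the prescribed output.
At the last check the output is $b$, so $A'=\phi(E_v)$ and the halves are restored.

For the hub $y$ of a loop, we obtain $\phi(E_y)$ from $A$ by replacing $\tau$ colors of $\phi(E_w)$ with $\tau$ colors of $\phi(F_w)$ from the other half.
This is possible, since each of these two supplies has as many colors as the last output of $w$, which is at least $\tau$.
The last check of $y$ has $A'=\phi(E_y)$, so the value held by $w$ drops by $\tau$.
For $y'$ we set $\phi(E_{y'})=A$.
At its last check, we obtain $A'$ from this set by replacing $b-\tau$ colors of $\phi(E_u)$ with colors of $\phi(F_u)$ from the other half.
This gives the output $\tau$, and the value held by $u$ drops by $b-\tau$.
At the other checks of $y$ and $y'$ we choose $A'$ as for ordinary hubs.

Now all inputs and outputs have the prescribed values, and the states obey the rules of the wire.
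Adjacent hubs have different cells, and thus disjoint sets of colors.
At each double check, the inputs form the profile of $\phi(Q)\setminus\phi(L)$ and the outputs form the profile of $\phi(R)$.
By Lemma~\ref{lem:gadgets}, the coloring extends to every gadget.
\end{claimproof}

The claims above prove Theorem~\ref{thm:simulation}.
\end{proof}

\paragraph{Concluding the proof.}
The main result is now immediate.

\begin{mainagain}
\kcol in even-hole-free graphs is \Wtwo-hard when parameterized by $k$.
\end{mainagain}
\begin{proof}
Given an $n$-vertex instance $(H,r)$ of \DS, apply Lemma~\ref{lem:program} and then Theorem~\ref{thm:simulation}.
We obtain an even-hole-free graph that is $k$-colorable, for $k=12\cdot 2^{r+3}$, if and only if $(H,r)$ is a yes-instance.
Since $\ell=\Oh(\log n+r)$, the construction takes time $2^{\Oh(r)}\cdot n^{\Oh(1)}$.
Thus it is a parameterized reduction.
\end{proof}

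\end{document}
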